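\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hX}{\hat X}
\newcommand{\hD}{\hat D}
\newcommand{\tX}{\tilde X}
\newcommand{\tD}{\tilde D}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\IH}{\mathit{IH}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\begin{center}
{\Large Nodal threefolds and the spectral bound}\\[1ex]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We improve Varchenko's bound for the number of nodes of a hypersurface
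in $\PP^4$ in every degree $d\geq5$. For instance, a sextic has at most
$310$ nodes and a septic at most $630$. We also bound the number of nodes
of an octic surface by $170$, under a hypothesis on the projections from
its nodes.
\end{abstract}

\section{Setup}

A complex variety is called \emph{nodal} if its only singularities are
ordinary double points. Write $\mu_n(d)$ for the largest number of nodes
of a nodal hypersurface of degree $d$ in $\PP^n$. Varchenko \cite{Va}
proved the bound for $\mu_n(d)$ conjectured by Arnold, using the
semicontinuity of the spectrum. For threefolds it reads
\[
\mu_4(d)\leq A(d)=\binom{2d}{4}-5\binom{d+1}{4}.
\]
The Segre cubic and the Burkhardt quartic attain $A(3)=10$ and $A(4)=45$.
Van Straten \cite{vS} found a quintic with $130$ nodes, while $A(5)=135$.
Other Hodge theoretic approaches \cite{DS}, \cite{CDKP} lead again to
Arnold's number. We show that the cubic and the quartic are the last cases
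in which it is attained, and we give a smaller bound.

For surfaces there is also Miyaoka's bound \cite{Mi}. Together with
Endra\ss' octic \cite{En} it gives $168\leq\mu_3(8)\leq174$. Our method
applies to an octic through its double solid.

Thus $X$ will denote a nodal threefold of one of two kinds: a hypersurface
of degree $d\geq3$ in $\PP^4$, or the double cover of $\PP^3$ branched along
a nodal surface $S$ of degree $d=8$. Let $N$ be the set of nodes of $X$,
let $\mu=|N|$, and let $H$ be the hyperplane class. Then $\Pic(X)=\ZZ H$.

\subsection{The defect}

The \emph{defect} $\delta$ of $X$ is the rank of $\Cl(X)/\Pic(X)$. We use
two known facts.
\begin{itemize}
\item[i)] The nodes impose exactly $\mu-\delta$ conditions on forms of
degree $2d-5$ if $X\subset\PP^4$, and on forms of degree $8$ if $X$ is a
double octic \cite{Cl}, \cite{We}, \cite{Cy}.
\item[ii)] The partial derivatives of a nodal form of degree $d$ in four
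or five variables have no nonzero syzygy with coefficients of degree
$\leq d-3$ \cite[\S2]{DS}.
\end{itemize}
All multiples of the partial derivatives vanish on $N$. Counting them gives
\begin{equation}\label{eq:defect}
\delta\geq\mu-h,\qquad
h=\begin{cases}
\binom{2d-1}{4}-5\binom d4&\text{if $X\subset\PP^4$,}\\
165-16=149&\text{if $X$ is a double octic.}
\end{cases}
\end{equation}
So many nodes force a large class group. We will bound the class group
from above.

\subsection{Examples}

\begin{example}\label{ex:classical}
The pair $(\mu,\delta)$ is $(10,5)$ for the Segre cubic and $(45,15)$ for
the Burkhardt quartic. In both cases \eqref{eq:defect} is an equality.
\end{example}

\begin{example}\label{ex:sextic}
For a sextic in $\PP^4$ we have $h=255$ and $A(6)=320$. A sextic attaining
Varchenko's bound would therefore have defect at least $65$.
\end{example}

\subsection{The theorems}

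\begin{theorem}\label{thm:main}
Let $d\geq5$ and put
\[
h=\binom{2d-1}{4}-5\binom d4,\qquad b=(d-1)^2,\qquad c=\frac{d^2b}{2}-h-b.
\]
Then
\[
\mu_4(d)\leq h+\frac{c-\sqrt{c^2-4hb}}{2}<A(d).
\]
This bound is smaller than $A(d)$ by $d^3/2+O(d^2)$.
\end{theorem}

The first values are as follows.
\[
\begin{array}{|c||c|c|c|c|c|c|}\hline
d&5&6&7&8&9&10\\\hline\hline
A(d)&135&320&651&1190&2010&3195\\\hline
\text{theorem \ref{thm:main}}&132&310&630&1149&1940&3084\\\hline
\end{array}
\]

Now let $p$ be a node of an octic surface $S=\{f=0\}$. Choose coordinates
$(t:x_1:x_2:x_3)$ with $p=(1:0:0:0)$, so that
$f=f_2t^6+f_3t^5+\dots+f_8$ with forms $f_k$ in $x_1,x_2,x_3$.

\begin{definition}\label{def:plain}
The node $p$ is \emph{plain} if the projection of $S$ from $p$ has
monodromy group $S_6$, and $f$ restricts to a square (possibly zero) on
only finitely many lines through $p$.
\end{definition}

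Both conditions hold if the discriminant of $f$ with respect to $t$ is
square free.

\begin{theorem}\label{thm:octic}
A nodal octic surface with at least nine plain nodes has at most $170$
nodes.
\end{theorem}

The proofs compare the second and fourth moments of the local classes of
Weil divisors. Similar moments occur in the anomaly equations which Park
and Taylor \cite{PT} use to bound the number of abelian gauge factors.
Our estimate for the fourth moment comes from a fibre square. Hodge index
arguments on fibre products have been used for other purposes by Kulikov
\cite{Ku} and Zhang \cite{Zh}.

\section{A quadratic identity}

Consider the $\delta$-dimensional space
\[
\Lambda=\{D\in\Cl(X)\otimes\RR\mid D.H^2=0\},\qquad
\langle D,D'\rangle=-D.D'.H,
\]
where the product is computed on a general member of $|H|$. The analytic
local class group at a node $q$ is $\ZZ$. Fixing a generator, we get a
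linear form $a_q\colon\Lambda\to\RR$. Up to sign, $a_q(D)$ is the degree
of $D$ on the exceptional curve of a small resolution of $q$.

\begin{proposition}\label{prop:frame}
For all $D\in\Lambda$ we have $\sum_{q\in N}a_q(D)^2=d\,\langle D,D\rangle$.
The form $\langle\,,\rangle$ is positive definite.
\end{proposition}

\begin{proof}
Let $\tX$ be the blowup of all nodes, with exceptional quadrics $Q_q$.
There is a unique lift $\tD$ of $D$ with $\tD.Q_q^2=0$ for all $q$. Its
restriction to $Q_q$ has bidegree $\pm(a_q(D)/2,-a_q(D)/2)$, so
\[
\tD^2.Q_q=-a_q(D)^2/2.
\]
It is therefore enough to show that $\tD.(dH-2\sum Q_q)$ is numerically
trivial.

If $X\subset\PP^4$, let $i$ be the embedding of $\tX$ into the blowup $P$
of $\PP^4$ along $N$. The space $H^4(P,\RR)$ is spanned by the squares of
$H$ and of the exceptional divisors. The class $i_*\tD$ is orthogonal to
these, hence zero. So $\tD.(dH-2\sum Q_q)=i^*i_*\tD=0$.

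If $X$ is a double octic, then $\tX$ is a double cover of the blowup of
$\PP^3$ along $N$. Let $\iota$ be the covering involution. The class
$\tD+\iota^*\tD$ is a combination of $H$ and the $Q_q$ which is orthogonal
to $H^2$ and all $Q_q^2$, so it vanishes. Hence $\tD$ is numerically
trivial on the fixed surface of $\iota$, whose class is $4H-\sum Q_q$.

Finally, a rational class on which all $a_q$ vanish is $\QQ$-Cartier,
hence a multiple of $H$. So the $a_q$ have no common kernel on $\Lambda$.
\end{proof}

For a divisor lying over a smooth contact surface of $S$, this identity is
Gallarati's count of the nodes on the contact curve \cite{Ga}. It is also
related to the computation of Hochster's theta pairing in \cite{MPSW}.

Define $v_q\in\Lambda$ by $a_q=\langle v_q,\cdot\,\rangle$ and put
$r_q=\langle v_q,v_q\rangle$. By the proposition, every symmetric
endomorphism $M$ of $\Lambda$ satisfies
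\begin{equation}\label{eq:trace}
\sum_{q\in N}\langle Mv_q,v_q\rangle=d\tr M,
\qquad\text{in particular}\qquad\sum_{q\in N}r_q=d\delta .
\end{equation}

\section{Families of curves and their squares}

We project $X$ to $\PP^2$ in one of three ways:
\begin{itemize}
\item[a)] $X\subset\PP^4$, and the centre is a general line;
\item[b)] $X$ is a double octic, and the centre is a general point of $\PP^3$;
\item[c)] $X$ is a double octic, and the centre is a plain node $p$.
\end{itemize}
Put $b=(d-1)^2$ in case a) and $b=7$ otherwise. Put $v=v_p$ in case c) and
$v=0$ otherwise. The aim of this section is the following estimate.

\begin{proposition}\label{prop:quartic}
Every symmetric endomorphism $M$ of $\Lambda$ satisfies
\[
\tr(M^2)+\frac{(\tr M)^2}{b}-\frac12\sum_{q\in N}\langle Mv_q,v_q\rangle^2
\;\geq\;\langle Mv,Mv\rangle-\frac23\langle Mv,v\rangle^2 .
\]
\end{proposition}

Let $X'$ be the blowup of $X$ in the finitely many points lying over the
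centre, and let $E$ be the exceptional divisor. It consists of $d$ planes
in case a), two planes in case b), and one quadric in case c). The
projection becomes a flat morphism $X'\to\PP^2$. Its fibres are plane curves
or double covers of lines. It has two further properties.
\begin{itemize}
\item[(P1)] All but finitely many fibres are integral.
\item[(P2)] On the first rational cohomology of a smooth fibre, only
scalars commute with the monodromy.
\end{itemize}
In case a), the family over a general line is a Lefschetz pencil on a
smooth surface in $\PP^3$. Its members are integral, and its monodromy is
absolutely irreducible. In case b), the family over a general line has
only simple collisions of branch points. This gives (P1) and shows that
the branch points have monodromy $S_8$. In case c), definition
\ref{def:plain} gives (P1) and monodromy $S_6$. For a hyperelliptic curve
of genus $g\geq2$ the group $S_{2g+2}$ acts absolutely irreducibly on the
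first cohomology modulo $2$. So (P2) holds in cases b) and c) as well.

Let $N'$ be the set of nodes $q$ of $X'$ with $v_q\neq0$. Choose an
effective Weil divisor on $X'$ which is not Cartier at any point of $N'$,
and blow it up. This gives a projective threefold $\hX$ in which each
$q\in N'$ is replaced by a curve $C_q\cong\PP^1$. Any remaining nodes are
factorial, so every Weil divisor on $\hX$ is Cartier. The morphism
$\pi\colon\hX\to\PP^2$ is again flat and satisfies (P1) and (P2). In
particular the locus $\Gamma\subset\hX$ where $\pi$ is not smooth has
dimension at most one.

The class of a line pulls back to $H-E$. We have $H.E=0$, $H^3=E^3=e$ and
$K_{\hX/\PP^2}=\kappa H-\lambda E$, with the following values.
\[
\begin{array}{|c||c|c|c|}\hline
&e&\kappa&\lambda\\\hline\hline
\text{a)}&d&d-2&1\\\hline
\text{b)}&2&3&1\\\hline
\text{c)}&2&3&2\\\hline
\end{array}
\]
In all cases $b=\kappa e+1$.

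The fibre squares $Y_0=X'\times_{\PP^2}X'$ and
$Y_1=\hX\times_{\PP^2}\hX$ are irreducible local complete intersections,
smooth in codimension one, hence normal. Let $Y$ be the normalized blowup
of $Y_1$ along the diagonal. The diagonal pulls back to a Cartier divisor
$\Delta$ on $Y$. For a class $\alpha$ on $\hX$, write $\alpha_1,\alpha_2$
for its two pullbacks to $Y$.

\begin{lemma}\label{lem:local}
For $q\in N'$, the proper transform $Z_q\subset Y$ of $C_q\times C_q$ is
isomorphic to $\PP^1\times\PP^1$. It lies in the smooth locus of $Y$ and
has normal bundle $\OO(-1,-1)^{\oplus2}$. In particular $Z_q^2=2$.
\end{lemma}

\begin{proof}
Near $q$, identify $X'$ with the cone of tensors of rank $\leq1$ in
$U\otimes V$, where $\dim U=\dim V=2$, in such a way that $C_q=\PP(U)$. The
normal space of $C_q$ at $[u]$ is $u\otimes V$. In local coordinates on
$\PP^2$, the projection extends to a submersion on $U\otimes V$. Its linear
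part is a surjection $\varphi\colon U\otimes V\to\CC^2$.

Let $W$ be the blowup of $\hX\times\hX$ along the diagonal, with exceptional
divisor $\mathcal E$. The centre cuts $C_q\times C_q$ in its diagonal curve.
So the proper transform $Z$ is isomorphic to $C_q\times C_q$, and
$\OO(\mathcal E)|_Z=\OO(1,1)$. We claim that taking the difference of the
two points in $U\otimes V$ induces an isomorphism
\[
N_{Z/W}\cong U\otimes V\otimes\OO(-1,-1).
\]
Away from the diagonal curve this says that
$(u\otimes V)\oplus(u'\otimes V)=U\otimes V$. Near the diagonal curve,
write the two points as
\[
(u_0+tu_1)\otimes m\qquad\text{and}\qquad(u_0+(t+s)u_1)\otimes(m+sn),
\]
with $m,n\in V$. Then $(t,s,m,n)$ are coordinates on $W$, with
$\mathcal E=\{s=0\}$ and $Z=\{m=n=0\}$. The difference divided by $s$ is
$u_1\otimes m+(u_0+(t+s)u_1)\otimes n$. This is an isomorphism in $(m,n)$,
which proves the claim.

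The difference of the two maps to $\PP^2$ is, near $Z$, a section of
$\OO(-\mathcal E)^{\oplus2}$ which vanishes on $Z$. Its normal derivative
is $\varphi\otimes1$, which is surjective. So its zero scheme is smooth of
dimension four along $Z$. As $Z\not\subset\mathcal E$, this zero scheme is
the proper transform of $Y_1$ near $Z$, and hence agrees there with $Y$.
The normal bundle of $Z$ in it is $\ker(\varphi)\otimes\OO(-1,-1)$.
\end{proof}

\begin{lemma}\label{lem:divisors}
\begin{itemize}
\item[i)] The morphism $Y\to Y_0$ is an isomorphism outside a closed subset
of $Y_0$ of dimension $\leq1$, whose preimage has dimension $\leq2$.
\item[ii)] The space $\Cl(Y)\otimes\QQ$ is spanned by $\Delta$ and the
classes $G_1,G_2$ with $G\in\Pic(\hX)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The exceptional locus of $Y_1\to Y_0$ consists of the products of $C_q$
with the fibre containing it. These are surfaces which map to curves or
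points. The map $Y\to Y_1$ is an isomorphism outside the copy of $\Gamma$ in
the diagonal. Over a point at which the fibre of $\pi$ has embedding
dimension $k$, the ideal of the diagonal has $k$ generators, so the fibre
of $Y\to Y_1$ has dimension at most $k-1$. We have $k\leq2$, except at
points of some $C_q$ where $d\pi=0$, and there $k=3$. Since $\varphi$ is
surjective, each $C_q$ contains at most one such point. This proves i).

ii) By i) we may work on $Y_1$. A divisor restricts to a correspondence on
the generic fibre of $\pi$, which acts on the first cohomology as a scalar
by (P2). After subtracting a multiple of $\Delta$ it acts as zero. On the
generic fibre of $Y_1$ it is then a rational combination of pullbacks from
the two factors. What remains is supported over curves in $\PP^2$. By
flatness and (P1), the preimage in $Y_1$ of an irreducible curve is
irreducible. So the remainder is a multiple of $H_1-E_1$.
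\end{proof}

Let $L=2H_1-E_1+2H_2-E_2$. This is the pullback of an ample class on $Y_0$.
We need the Hodge--Riemann inequality for $L$, although $L$ is not ample on
$Y$. Recall from \cite{Sa}, \cite{dCM} that the intersection cohomology of
a projective variety carries a pure Hodge structure, that the natural map
$H^k\to\IH^k$ is a morphism of mixed Hodge structures, and that hard
Lefschetz and the Hodge--Riemann relations hold on $\IH^*$ for every ample
class.

\begin{lemma}\label{lem:HR}
Let $\Xi\in H^4(Y,\RR)$ be a real combination of products of two Cartier
divisors and of the classes of the $Z_q$. If $\Xi.L.F=0$ for every Weil
divisor $F$ on $Y$, then $\Xi^2\geq0$.
\end{lemma}

\begin{proof}
Let $T\subset\IH^2(Y,\RR)$ be the span of the rational classes of type
$(1,1)$. Intersection cohomology is a direct summand of the cohomology of a
resolution. By the Lefschetz $(1,1)$ theorem, the image of $T$ in
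$H_6(Y,\RR)$ therefore consists of divisor classes. Hence
$\Xi.L.\gamma=0$ for all $\gamma\in T$.

Let $Y^\circ$ be the common open subset of $Y$ and $Y_0$ given by lemma
\ref{lem:divisors}. Its complement has codimension at least two in both.
So restriction identifies both $\IH^2(Y)$ and $\IH^2(Y_0)$ with the weight
two part of $\IH^2(Y^\circ)$. A general intersection of two members of a
large multiple of $L$ lies in $Y^\circ$, so this identification respects
the form $L^2.\beta.\gamma$. By hard Lefschetz on $Y_0$, this form is
nondegenerate on $T$.

Let $L'$ be ample on $Y$ and put $L_\epsilon=L+\epsilon L'$ for rational
$\epsilon>0$. In $\IH^4(Y,\RR)$ we have a Lefschetz decomposition
\[
\Xi=\Xi_\epsilon+L_\epsilon\beta_\epsilon,
\]
where $\beta_\epsilon\in T$ and $\Xi_\epsilon$ is $L_\epsilon$-primitive of
type $(2,2)$. For all $\gamma\in T$,
\[
L_\epsilon^2.\beta_\epsilon.\gamma=L_\epsilon.\Xi.\gamma
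=\epsilon\,L'.\Xi.\gamma .
\]
By nondegeneracy, $\beta_\epsilon\to0$ as $\epsilon\to0$. The
Hodge--Riemann relations give $\Xi_\epsilon^2\geq0$, so
$\Xi^2\geq L_\epsilon^2.\beta_\epsilon^2$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:quartic}]
For classes $\alpha,\beta$ on $\hX$ of the appropriate degrees we have
\[
\alpha_1.\beta_2=\pi_*\alpha.\pi_*\beta,\qquad
\Delta.\alpha_1.\beta_2=\alpha.\beta,\qquad
\Delta^2.\alpha_1=-K_{\hX/\PP^2}.\alpha .
\]
For the last two formulas, note that $\Delta$ is a prime divisor by lemma
\ref{lem:divisors}. It maps isomorphically to $\hX$ outside the codimension
two set $\Gamma$, and there its normal bundle is the relative tangent
bundle. If $\ell$ is the class of a line in $\PP^2$, then
\[
\pi_*H=\pi_*E=e,\qquad\pi_*(H^2)=e\ell,\qquad\pi_*(E^2)=-e\ell .
\]

Lift $D\in\Lambda$ to a class $\hD$ on $\hX$. In cases a) and b) take the
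lift which is trivial on $E$, and in case c) the one with $\hD.E^2=0$. As
in proposition \ref{prop:frame}, we have
$\hD.\hD'.E=-\frac12\langle v,D\rangle\langle v,D'\rangle$. Hence
\begin{gather*}
\pi_*\hD=\pi_*(\hD H)=\pi_*(\hD E)=0,\\
\pi_*(\hD\hD')=-\Bigl(\langle D,D'\rangle
-\tfrac12\langle v,D\rangle\langle v,D'\rangle\Bigr)\ell .
\end{gather*}

Choose an orthonormal basis $D^{(i)}$ of $\Lambda$ with
$MD^{(i)}=x_iD^{(i)}$. Put $z=\langle Mv,v\rangle$ and
\[
\Theta=\sum_ix_i\hD^{(i)}_1\hD^{(i)}_2,\qquad
\sigma=\Delta H_1-\frac1eH_1H_2,\qquad
\tau=\Delta E_1-\frac1eE_1E_2 .
\]
The formulas above and lemma \ref{lem:local} give
\begin{align*}
\Theta^2&=\tr(M^2)-\langle Mv,Mv\rangle+z^2/4,&
\sigma^2&=-\kappa e-2+1=-b,\\
\Theta.\sigma&=-\tr M,&\tau^2&=\lambda e-2+1,\\
\Theta.\tau&=-z/2,&Z_q^2&=2,\\
\Theta.Z_q&=\langle Mv_q,v_q\rangle .
\end{align*}
The classes $\sigma$, $\tau$ and the $Z_q$ are pairwise orthogonal. Indeed
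$H.E=0$, the $Z_q$ are disjoint, and $H$ and $E$ are trivial on $C_q$. Define
\[
\Xi=\Theta-\frac{\tr M}{b}\,\sigma+\frac z6\,\tau
-\frac12\sum_{q\in N'}\langle Mv_q,v_q\rangle Z_q .
\]
In case c) we have $\tau^2=3$, and otherwise $z=0$. So in all cases
$\Xi.\sigma=\Xi.\tau=0$.

We check the hypothesis of lemma \ref{lem:HR}. Let $\alpha\in\{H,E\}$,
$G\in\Pic(\hX)$ and $j\in\{1,2\}$. We claim that $\alpha_1G_j$ is orthogonal
to every summand of $\Xi$. For $Z_q$ this is clear, and for $\Theta$ it
follows from $\pi_*\hD=\pi_*(\hD\alpha)=0$. For $\sigma$ and $\tau$ the
only products not killed by $H.E=0$ are
\begin{align*}
\sigma.H_1G_1&=H^2G-H^2G=0,&\sigma.H_1G_2&=H^2G-HG(H-E)=0,\\
\tau.E_1G_1&=E^2G-E^2G=0,&\tau.E_1G_2&=E^2G+EG(H-E)=0.
\end{align*}
This proves the claim. Together with $\Xi.\sigma=\Xi.\tau=0$ it gives
$\Xi.\alpha_1.\Delta=0$. The same holds with the two factors exchanged. By
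lemma \ref{lem:divisors}, we get $\Xi.L.F=0$ for all $F$. Therefore
\[
0\leq\Xi^2=\tr(M^2)-\langle Mv,Mv\rangle+\frac{z^2}{4}
+\frac{(\tr M)^2}{b}-\frac{z^2}{12}
-\frac12\sum_{q\in N'}\langle Mv_q,v_q\rangle^2 .
\]
The sum over $N'$ equals the sum over $N$ minus $z^2$. Since
$\frac14-\frac1{12}+\frac12=\frac23$, the proposition follows.
\end{proof}

\section{The proofs of theorems \ref{thm:main} and \ref{thm:octic}}

Take $M=\mathrm{id}$ in case a) or b). By \eqref{eq:trace} the mean value of
the $r_q$ is $d\delta/\mu$, so proposition \ref{prop:quartic} becomes
\begin{equation}\label{eq:variance}
\sum_{q\in N}\Bigl(r_q-\frac{d\delta}{\mu}\Bigr)^2
\leq2\delta+\frac{2\delta^2}{b}-\frac{d^2\delta^2}{\mu}.
\end{equation}
In particular, if $\delta>0$ then
\begin{equation}\label{eq:key}
\mu\Bigl(1+\frac b\delta\Bigr)\geq\frac{d^2b}{2}.
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:main}]
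Consider the polynomial
\[
R(x)=(x+h)(x+b)-\frac{d^2b}{2}x=x^2-cx+hb,
\]
and put
\[
g=A(d)-h=\binom{2d-1}{3}-5\binom d3=\frac{(d-1)(b+1)}{2}.
\]
Then $g+b=(d-1)d^2/2$. Expanding the binomial coefficients gives
$h-(d-2)g=-\binom{d-1}{4}$. Hence
\[
R(g)=(g+b)\bigl(g+h-(d-1)g\bigr)=-(g+b)\binom{d-1}{4}<0
\]
for $d\geq5$. Since $R(0)>0$, the roots of $R$ are real and satisfy
$0<x_-<g<x_+$.

Now let $X$ have $\mu=h+x$ nodes. We must show that $x\leq x_-$, so we may
assume $x>0$. By \eqref{eq:defect} we have $\delta\geq x$. So
\eqref{eq:key} gives $(h+x)(1+b/x)\geq d^2b/2$, that is $R(x)\geq0$.
Varchenko's bound says $x\leq g<x_+$. Therefore $x\leq x_-$.

Finally $c=d^4/24+O(d^3)$, so $x_-\leq2hb/c=O(d^2)$, whereas
$g=d^3/2+O(d^2)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:octic}]
Suppose that $\mu\geq171$. Miyaoka's bound gives $\mu\leq174$. From
\eqref{eq:defect} and \eqref{eq:key} we get
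\[
\mu-149\leq\delta\leq\frac{7\mu}{224-\mu}.
\]
This leaves only $(\mu,\delta)=(172,23)$ and $(171,22)$.

$\mu=172$: The right hand side of \eqref{eq:variance} is less than $0.31$.
So among nine plain nodes there is one, say $p$, with
$|r_p-184/172|<0.19$. Then $0.87<r_p<1.26$. Apply proposition
\ref{prop:quartic} in case c) with $M=\mathrm{id}$. Its right hand side is
$r_p-\frac23r_p^2>0.2$. Its left hand side is at most
$23+23^2/7-184^2/344<0.16$, a contradiction.

$\mu=171$: The right hand side of \eqref{eq:variance} is less than $1.14$.
So some plain node $p$ has $|r_p-176/171|<0.36$, and hence $r=r_p>2/3$. For
$x\in\RR$, let $M$ be multiplication by $x$ on $\RR v_p$ and the identity on
its orthogonal complement. By \eqref{eq:trace} and the Cauchy--Schwarz
inequality,
\[
\sum_{q\neq p}\langle Mv_q,v_q\rangle^2\geq\frac{(168+(8-r)x)^2}{170}.
\]
Proposition \ref{prop:quartic} in case c) now gives
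\[
21+x^2+\frac{(21+x)^2}{7}-\frac{(168+(8-r)x)^2}{340}
-rx^2+\frac{r^2x^2}{6}\geq0 .
\]
After multiplication by $85$ this reads
\[
84-(162-84r)x+\Bigl(\frac{568}{7}-81r+\frac{167}{12}r^2\Bigr)x^2\geq0
\qquad\text{for all }x\in\RR .
\]
The discriminant of the left hand side is $340(7r^2-3)$. It is positive
because $r>2/3$, a contradiction.
\end{proof}

\section{Examples revisited}

\begin{example}
The two threefolds of example \ref{ex:classical} give equality in
\eqref{eq:key}:
\[
10\Bigl(1+\frac45\Bigr)=\frac{9\cdot4}{2},\qquad
45\Bigl(1+\frac9{15}\Bigr)=\frac{16\cdot9}{2}.
\]
So the factor $\frac12$ in proposition \ref{prop:quartic} cannot be
increased. For the sextic of example \ref{ex:sextic}, inequality
\eqref{eq:key} gives $\delta\leq61$, against $\delta\geq65$.
\end{example}

\begin{example}
As a further check, the argument of case b) also applies to a double solid
branched along a sextic. Here $d=6$, $\kappa=2$, $b=5$ and $h=52$. With
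$x=\mu-52$ we obtain $(x-13)(x-20)\geq0$. Miyaoka's bound gives $x\leq14$,
so $\mu\leq65$. This is the bound of Jaffe and Ruberman \cite{JR}, which is
attained by Barth's sextic \cite{Ba}.
\end{example}

\section{Concluding remarks}

Theorem \ref{thm:main} shows that, for $d\geq3$, Varchenko's bound for
threefolds is attained exactly when $d=3$ or $d=4$. It does not determine
$\mu_4(d)$, and it does not change the leading term $11d^4/24$.

We have not been able to remove the hypothesis of theorem \ref{thm:octic},
so the inequality $\mu_3(8)\leq170$ is not proved here. One obstacle is a
plane through $p$ which touches $S$ along a quartic curve. Then (P1) fails,
the fourfold $Y$ acquires further divisors, and lemma \ref{lem:HR} no longer
applies to $\Xi$. What the theorem does show is that on an octic with more
than $170$ nodes, all but at most eight nodes fail to be plain.

\end{document}
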